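\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}

\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Setup}[Lemma]{Setup}
\newtheorem{Construction}[Lemma]{Construction}
\newtheorem{Remark}[Lemma]{Remark}

\begin{document}

\title[Moore's conjecture]
{Moore's conjecture for finitely generated modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Bousfield localization, cofibrant module, controlled complex,
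group ring, subgroup of finite index}
\subjclass[2020]{20C07, 20J05, 16E05, 18G80}

\begin{abstract}
A projective module over a group ring remains projective over a
subgroup of finite index.  A conjecture of Moore, recorded in 1976,
predicts that only torsion in the group can obstruct the converse.

This paper proves the conjecture for finitely generated modules, over
all groups and all coefficient rings.  The proof shows that a Bousfield
localization of the homotopy category of projective modules annihilates
every complex whose differentials are supported on a fixed finite
subset of the group.

The method also applies to cofibrant modules and to periodic modules.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

A classical theorem of Serre says that a torsion-free group has the same
cohomological dimension as each of its subgroups of finite index.  It
can be read as a statement about particular modules: if a syzygy of the
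trivial module is projective over the subgroup, then it is projective
over the whole group.

{\em Moore's conjecture}, recorded by Chouinard in \cite{Chouinard},
predicts the same behaviour for other modules.  Let $R$ be a ring, $G$ a
group, and $H$ a subgroup of finite index.  The triple $(G,H,R)$
satisfies {\em Moore's condition} if each $x \in G \setminus H$ either
has $\langle x \rangle \cap H \neq 1$ or has finite order invertible in
$R$.  This is automatic when $G$ is torsion-free.  The conjecture says
that under this condition, an $RG$-module which is projective over $RH$
is projective over $RG$.

Chouinard proved the conjecture for finite groups, and for finitely
generated modules over locally finite groups.  Aljadeff, Cornick,
Ginosar, and Kropholler proved it for finitely generated modules over
the groups in Kropholler's class ${\bf H}\mathfrak{F}$, see \cite{ACGK}.
Aljadeff treated groups with torsion-free profinite completion in
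\cite{Aljadeff}.  Aljadeff and Meir treated arbitrary modules over
${\bf LH}\mathfrak{F}$-groups, as well as groups which satisfy an
analogue of Serre's theorem on products of Bocksteins, see \cite{AM}.
Further classes of groups are considered in \cite[sec.\ 5]{ER}.  Each of
these results restricts the group.

The present paper settles the finitely generated case with no
restriction on $G$ or $R$.  Theorem \ref{thm:Moore} says the following.

\medskip
\noindent
{\em If $(G,H,R)$ satisfies Moore's condition, then each finitely
generated $RG$-module which is projective over $RH$ is projective over
$RG$.}
\medskip

\noindent
Finite generation is essential to the proof, and no claim is made here
about the conjecture for other modules.

{\em The framework} resembles that of J\o rgensen's paper \cite{Jorgensen}.
There, a class of acyclic complexes is viewed as a kernel in the
homotopy category of projective modules, Bousfield localization gives an
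adjoint to its inclusion, and the resulting null homotopies are turned
into liftings of module homomorphisms.  The kernel used here is the
category $\sE(G)$ of complexes which are contractible over every finite
subgroup.  Its inclusion has a left-adjoint $e^*$, and the main step is
to prove
\begin{equation}
\label{equ:vanishing}
  e^* X = 0
\end{equation}
when $X$ is {\em controlled}.  A complex of free modules is controlled
if all entries of all its differentials are supported on one finite
subset $S$ of $G$.

The reason for \eqref{equ:vanishing} is geometric.  A controlled complex
only sees those simplices in the classifying space of $G$ whose
successive vertices differ by elements of $S$.  There are only
exponentially many of these in dimension $n$.  I will show that for
large $n$, they can be mapped equivariantly to a complex of dimension
less than $n$ with virtually abelian stabilizers.  The bound on $n$
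depends only on the size of $S$.

Several ideas in this argument are borrowed.  The use of step functions
goes back to Segal \cite{Segal}.  That small volume forces a cover of
low multiplicity is a theme of Gromov \cite{Gromov} and Papasoglu
\cite{Papasoglu}.  The probability measures in construction
\ref{con:psi} are modelled on those of Besson, Courtois, and Gallot
\cite{BCG}, and the exponential random variables are used as in
\cite{MPX}.  The last step imitates the Margulis lemma.  I also recall,
without having checked the reference, that a vanishing principle for
rational chains with bounded steps occurs in recent work of OpenAI on
the Bass trace conjecture.  No result from that work is used.

Section \ref{sec:adjoint} constructs $e^*$.  Section \ref{sec:step}
contains the geometry, and section \ref{sec:controlled} deduces
\eqref{equ:vanishing}.  Section \ref{sec:Moore} proves the finitely
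generated case of Moore's conjecture and gives applications to cofibrant
and periodic modules.

\section{The adjoint functor $e^*$}
\label{sec:adjoint}

This section sets up the localization and finds some complexes which it
annihilates.

\begin{Setup}
Let $R$ be a ring and $G$ a group.  Modules are left-modules, and $\sK$
is the homotopy category of complexes of projective $RG$-modules.
Unadorned tensor products are over $\BZ$ and carry the diagonal action
of $G$.

Recall that $L \otimes M$ is projective if $M$ is a projective
$RG$-module and $L$ is a $\BZ G$-module which is free over $\BZ$.
Recall also that $\BZ[G/V] \otimes M \cong \Ind_V^G M$ for each subgroup
$V$ and each $RG$-module $M$.
\end{Setup}

\begin{Definition}
Let $\sE(G)$ be the full subcategory of $\sK$ consisting of the
complexes which are contractible over $RF$ for each finite subgroup $F$
of $G$.
\end{Definition}

\begin{Construction}
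Let $W$ be the cellular chain complex of a classifying space for proper
actions of $G$, and let $\widetilde{W}$ be the mapping cone of the
augmentation $W \rightarrow \BZ$.  Each term of $W$ is a sum of modules
$\BZ[G/F]$ with $F$ finite, and $\widetilde{W}$ is contractible over
each finite subgroup.  Hence $e^*X = \widetilde{W} \otimes X$ defines a
triangulated functor $e^* : \sK \rightarrow \sE(G)$.
\end{Construction}

\begin{Proposition}
\label{pro:adjoint}
The functor $e^*$ is left-adjoint to the inclusion of $\sE(G)$ in $\sK$.
In particular, $e^*X = 0$ if and only if $\Hom_{\sK}(X,Y) = 0$ for each
$Y$ in $\sE(G)$.
\end{Proposition}

\begin{proof}
Let $Y$ be in $\sE(G)$.  The skeleta give a degreewise split filtration
of $W \otimes X$ whose quotients are sums of shifts of complexes
$\Ind_F^G X$ with $F$ finite.  The complex
$\Hom_{RG}(\Ind_F^G X,Y) \cong \Hom_{RF}(X,Y)$ is exact.  So
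$\Hom_{RG}(W \otimes X,Y)$ is the limit of a tower of surjections
between exact complexes, and is exact.  The distinguished triangle
$W \otimes X \rightarrow X \rightarrow e^*X \rightarrow$ now gives
$\Hom_{\sK}(e^*X,Y) \cong \Hom_{\sK}(X,Y)$.
\end{proof}

\begin{Lemma}
\label{lem:abelian}
Let $C$ be a bounded complex of permutation $\BZ G$-modules whose
stabilizers are finitely generated and virtually abelian.  Then
$e^*(C \otimes X) = 0$ for each $X$ in $\sK$.
\end{Lemma}

\begin{proof}
It is enough to consider $C = \BZ[G/V]$.  By proposition
\ref{pro:adjoint}, it is then enough to show that each $Y$ in $\sE(G)$
is contractible over $RV$.

The group $V$ has finite virtual cohomological dimension, so it acts on
a finite dimensional contractible complex with finite stabilizers, see
\cite[thm.\ VIII.11.1]{Brown}.  Subdivide so that stabilizers fix cells
pointwise.  Let $L$ be the cellular chain complex and $\widetilde{L}$
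the cone of its augmentation.

The complex $L \otimes Y$ is finitely built from sums of complexes
$\Ind_F^V Y$ with $F$ finite, so it is contractible over $RV$.  The
complex $\widetilde{L}$ is bounded and exact.  Its soft truncations give
a finite filtration whose quotients are contractible complexes of
$\BZ$-free $\BZ V$-modules.  Hence $\widetilde{L} \otimes Y$ has a
finite filtration whose quotients are contractible complexes of
projective $RV$-modules.  This filtration is degreewise split, so
$\widetilde{L} \otimes Y$ is contractible.  It follows that $Y$ is
contractible over $RV$.
\end{proof}

\begin{Remark}
\label{rmk:Thompson}
The category $\sE(G)$ can be non-zero.  Thompson's group $G$ is
torsion-free of type $FP_{\infty}$ and has $H^*(G,\BZ G) = 0$, see
\cite{BG}.  Dualizing a resolution of $\BZ$ by finitely generated free
$\BZ G$-modules therefore gives an exact complex.  It is contractible
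over $\BZ$.  It is not contractible over $\BZ G$, since dualizing again
returns the resolution.
\end{Remark}

\section{Step functions}
\label{sec:step}

The goal of this section is theorem \ref{thm:compression}, which
compresses the simplices with short steps into a complex of smaller
dimension.  No modules over $R$ occur.

\begin{Setup}
\label{set:words}
Fix an integer $D \geq 2$ and put $\lambda = 2\log D$.  In this section,
$G$ is generated by a symmetric set $S$ with $1 \in S$ and $|S| \leq D$,
and $d$ is the left-invariant word metric.  A closed ball of integer
radius $\rho$ has at most $D^{\rho}$ elements.  The positive integer $n$
will be chosen in setup \ref{set:constants}.
\end{Setup}

\begin{Definition}
\label{def:steps}
Let $\cX$ be the set of right-continuous step functions
$f : [0,n) \rightarrow G$ whose jumps have total length at most $n$.
Give it the metric $\int_0^n d(f(\tau),f'(\tau))\,d\tau$.  The group $G$
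acts freely and isometrically by left multiplication.

A tuple $\mathbf{g} = (g_0,\ldots,g_j)$ with $j \leq n$ is
{\em admissible} if $\sum_i d(g_{i-1},g_i) \leq n$.  It defines a
singular simplex $t \mapsto f_{\mathbf{g},t}$ in $\cX$, with domain
\[
  \Delta^j = \{\, t \mid 0 \leq t_1 \leq \cdots \leq t_j \leq n \,\},
\]
where $f_{\mathbf{g},t}(\tau) = g_i$ if exactly $i$ of the numbers
$t_1,\ldots,t_j$ are at most $\tau$.  Deleting an entry of $\mathbf{g}$
preserves admissibility and gives the corresponding face.

A {\em path} is a tuple $(g_0,\ldots,g_n)$ with $g_0 = 1$ and
$g_{i-1}^{-1}g_i \in S$.  There are at most $D^n$ paths, and the
$G$-translates of their simplices cover $\cX$.  In particular, a
positive, continuous, $G$-invariant function on $\cX$ has a positive
lower bound.
\end{Definition}

\begin{Definition}
Let $\omega$ be a non-negative step function on $[0,n)$.  A function
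$F : \cX \rightarrow \BR$ {\em has weight} $\omega$ if it is
$G$-invariant and
\[
  |F(f) - F(f')| \leq \int_0^n \omega(\tau)\,d(f(\tau),f'(\tau))\,d\tau
  \quad \mbox{for all } f,f' \in \cX.
\]
\end{Definition}

\begin{Lemma}
\label{lem:grid}
Let $F_1,\ldots,F_N$ have weights $\omega_1,\ldots,\omega_N$, with
$N \geq n$, and suppose
\begin{equation}
\label{equ:small}
  e^2 D \, \frac{N}{n}
  \Big( \frac{1}{n} \sum_{i=1}^N \int_0^n \omega_i^2 \Big)^{1/2} < 1.
\end{equation}
Then $\cX$ is covered by $G$-invariant open sets $U_1,\ldots,U_n$ such
that $|F_i(f) - F_i(f')| < 1$ for all $i$ whenever $f$ and $f'$ are in
the same connected component of some $U_c$.
\end{Lemma}

\begin{proof}
Put $\Omega = \sum_i \omega_i^2$.  For a path $\mathbf{g}$, the distance
between $f_{\mathbf{g},t}(\tau)$ and $f_{\mathbf{g},t'}(\tau)$ is at
most the number of $l$ for which $\tau$ lies between $t_l$ and $t'_l$.
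Hence $t \mapsto F_i(f_{\mathbf{g},t})$ is Lipschitz, and almost
everywhere its $l$-th partial derivative has absolute value at most
$\omega_i(t_l)$.

Let $J \subseteq \{1,\ldots,N\}$ have $n$ elements and put
$F_J = (F_i)_{i \in J}$.  By Hadamard's inequality, the Jacobian of
$t \mapsto F_J(f_{\mathbf{g},t})$ has absolute value at most
$\prod_l \Omega(t_l)^{1/2}$.  The area formula bounds the Lebesgue
measure of the compact set $F_J(\cX) \subseteq \BR^n$ by
\[
  D^n \int_{\Delta^n} \prod_l \Omega(t_l)^{1/2}\,dt
  = \frac{D^n}{n!} \Big( \int_0^n \Omega^{1/2} \Big)^n
  \leq (eD)^n \Big( \frac{1}{n} \int_0^n \Omega \Big)^{n/2}.
\]
The last step uses the Cauchy--Schwarz inequality and $n^n \leq e^n n!$.
There are at most $(eN/n)^n$ sets $J$, so \eqref{equ:small} shows that
these measures sum to less than $1$.

Consequently there is $\theta \in [0,1)^N$ such that no $F_J(\cX)$ meets
$\theta_J + \BZ^J$.  So the $n$-th smallest of the distances from
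$F_i(f)$ to $\theta_i + \BZ$ is positive for each $f$.  It is bounded
below by some $\epsilon$ with $0 < \epsilon < 1/2$.  Choose distinct
numbers $\epsilon_1,\ldots,\epsilon_n$ in $(0,\epsilon)$ and put
\[
  U_c = \{\, f \mid F_i(f) \notin \theta_i + \epsilon_c + \BZ
        \mbox{ for each } i \,\}.
\]
If $f$ were in no $U_c$, there would be $n$ distinct indices $i$ with
$F_i(f)$ at distance less than $\epsilon$ from $\theta_i + \BZ$.  So the
$U_c$ cover $\cX$.  Each $F_i$ maps a component of $U_c$ into an open
interval of length $1$.
\end{proof}

It remains to find functions which satisfy \eqref{equ:small} and force
the components to have small stabilizers.

\begin{Setup}
\label{set:constants}
For a positive integer $a$, let $k$ be the least integer with
$D^{400a}(19/20)^k \leq 1/20$, and put
\[
  q = \lceil 64\lambda(k+1) \rceil, \qquad
  L = \lceil 8\log(eD(q+1)) \rceil.
\]
As $a \rightarrow \infty$ with $D$ fixed, $k$ and $q$ are $O(a)$, and
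$L$ is $O(\log a)$.  So $a$ can be fixed with
\begin{equation}
\label{equ:choice_a}
  17 e^2 D \lambda (L+1) \sqrt{L/a} < 1.
\end{equation}
Next put
\[
  b = ak^2, \qquad r = 5000\,b, \qquad m = 2D^r.
\]
Finally, fix a multiple $n$ of $b$ so large that
\begin{equation}
\label{equ:choice_n}
  n \geq m \qquad \mbox{and} \qquad
  m \Big( \frac{40m}{nr} \Big)^2 \leq \frac{33 L \lambda^2}{a}.
\end{equation}
All these numbers depend only on $D$.

Cut $[0,n)$ into $n/a$ half-open {\em short} intervals of length $a$,
and also into $n/b$ half-open {\em long} intervals of length $b$.
\end{Setup}

\begin{Definition}
Define a second $G$-invariant metric on $\cX$ by
\[
  \delta(f,f') = \frac{1}{n} \int_0^n
  \min\Big( 1, \frac{d(f(\tau),f'(\tau))}{r} \Big)\,d\tau.
\]
Call $f$ and $f'$ {\em far} if $\delta(f,gf') > 1/5$ for each $g \in G$.
This depends only on the orbits of $f$ and $f'$.
\end{Definition}

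\begin{Construction}
\label{con:psi}
For a short or long interval $I$ of length $\ell$, define a probability
measure $p_f^I$ on $G$ by letting $p_f^I(c)$ be proportional to
\[
  \exp\Big( -\frac{\lambda}{\ell} \int_I d(f(\tau),c)\,d\tau \Big).
\]
The normalizing sum converges since $e^{\lambda} = D^2$.  One has
$p_{gf}^I(gc) = p_f^I(c)$, and comparing numerators and denominators
gives
\begin{equation}
\label{equ:log_Lipschitz}
  |\log p_f^I(c) - \log p_{f'}^I(c)|
  \leq \frac{2\lambda}{\ell} \int_I d(f(\tau),f'(\tau))\,d\tau.
\end{equation}

Now make the following independent random choices: a short interval
$I_0$ and long intervals $I_1,\ldots,I_k$, all uniformly distributed,
and an exponential variable $E_z$ of rate $1$ for each orbit $z$ of the
diagonal action of $G$ on $G^{k+1}$.  Put
\[
  w_f(z) = \sum_{(c_0,\ldots,c_k) \in z} \; \prod_{i=0}^k p_f^{I_i}(c_i),
  \qquad
  \psi(f) = \log \inf_z \frac{E_z}{w_f(z)}.
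\]
Here $w_f$ is a probability measure on the set of orbits, and
$w_{gf} = w_f$.  For a fixed $f$, the infimum is exponential of rate
$1$, so $\psi(f)$ is almost surely finite.  By
\eqref{equ:log_Lipschitz}, each function $f \mapsto \log w_f(z)$ has
weight
\[
  \omega = 2\lambda \Big( \frac{1}{a} 1_{I_0}
           + \frac{1}{b} \sum_{i=1}^k 1_{I_i} \Big).
\]
So almost surely, $\psi$ is finite on all of $\cX$ and has weight
$\omega$.  The triangle inequality in $L^2$ and the equation $b = ak^2$
give the first formula below, for every outcome.  The second, an
expectation, holds for each $\tau$.
\begin{equation}
\label{equ:omega}
  \int_0^n \omega^2 \leq \frac{16\lambda^2}{a}, \qquad
  \mathbb{E}\,\omega(\tau) = \frac{2\lambda(k+1)}{n}.
\end{equation}
\end{Construction}

\begin{Lemma}
\label{lem:pair}
If $f$ and $f'$ are far, then $|\psi(f) - \psi(f')| > 1/2$ with
probability at least $1/2$.
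\end{Lemma}

\begin{proof}
Call an interval $I$ of length $\ell$ {\em quiet} for $f$ if $f(I)$ has
diameter at most $40\ell$.  The jumps of $f$ have total length at most
$n$.  So at most a fraction $1/40$ of the short intervals fail to be
quiet, and likewise for the long ones.

Let $Z_f^I$ be the closed ball of radius $200\ell$ around the value $x$
of $f$ at the left endpoint of $I$.  If $I$ is quiet, then the average
of $d(f(\tau),c)$ over $I$ differs from $d(x,c)$ by at most $40\ell$.
Hence $p_f^I(c) \leq D^{160\ell - 2d(x,c)}$, and
\begin{equation}
\label{equ:tail}
  p_f^I(G \setminus Z_f^I)
  \leq D^{160\ell} \sum_{j > 200\ell} D^{-j} \leq 2^{-40\ell}.
\end{equation}

Fix $g \in G$.  Say that a long interval $I$ {\em excludes} $g$ if it is
quiet for both $f$ and $f'$, and $Z_f^I \cap gZ_{f'}^I = \emptyset$.
Since $\delta(f,gf') > 1/5$, the inequality
$d(f(\tau),gf'(\tau)) > r/10 = 500b$ holds on more than a tenth of
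$[0,n)$.  If a long interval contains such a $\tau$ and is quiet for
both functions, then the centres of $Z_f^I$ and $gZ_{f'}^I$ are more
than $420b$ apart, so the interval excludes $g$.  Thus at least a
fraction $1/10 - 2/40 = 1/20$ of the long intervals exclude $g$.

Given $I_0$, at most $D^{400a}$ elements $g$ satisfy
$Z_f^{I_0} \cap gZ_{f'}^{I_0} \neq \emptyset$.  By the choice of $k$,
with probability at least $19/20$ each of them is excluded by one of
$I_1,\ldots,I_k$.  With probability at least $19/20$, the interval $I_0$
is quiet for both $f$ and $f'$.  Condition on a choice of intervals with
both properties.

Let $\cO$ be the set of orbits of tuples $(c_0,\ldots,c_k)$ with
$c_i \in Z_f^{I_i}$ for each $I_i$ which is quiet for $f$.  Define
$\cO'$ in the same way from $f'$.  These sets are disjoint.  Indeed, a
common orbit would give $c_i = gc'_i$ for all $i$, with
$Z_f^{I_0} \cap gZ_{f'}^{I_0} \neq \emptyset$ and with no $I_i$
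excluding $g$.  By \eqref{equ:tail}, both $w_f(\cO)$ and $w_{f'}(\cO')$
are at least $1 - 2^{-40a} - k2^{-40b} \geq 99/100$.

Define $\xi$ like $\psi(f)$, but with the infimum taken over $\cO$, and
define $\xi'$ similarly from $f'$ and $\cO'$.  The probability that
$\xi \neq \psi(f)$ is $1 - w_f(\cO) \leq 1/100$, and likewise for
$\xi'$.  The variables $\xi$ and $\xi'$ are independent.  As the
logarithm of an exponential variable, $\xi$ has density at most $1/e$.
So $|\xi - \xi'| \leq 1/2$ has probability at most $1/e$.

Altogether, $|\psi(f) - \psi(f')| \leq 1/2$ has probability at most
$1/10 + 2/100 + 1/e < 1/2$.
\end{proof}

\begin{Lemma}
\label{lem:family}
There are functions $\psi_1,\ldots,\psi_{Ln}$ on $\cX$, with weights
satisfying $\int \omega_i^2 \leq 16\lambda^2/a$, such that for each far
pair $f,f'$ some $i$ has $|\psi_i(f) - \psi_i(f')| > 1/4$.
\end{Lemma}

\begin{proof}
Cover $[0,n]$ by $qn$ consecutive closed intervals of length $1/q$.  A
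path $\mathbf{g}$ and a weakly increasing sequence $J_1,\ldots,J_n$ of
these intervals define a {\em cell}
\[
  \Sigma = \{\, f_{\mathbf{g},t} \mid
           t \in \Delta^n,\ t_l \in J_l \mbox{ for each } l \,\}.
\]
The $G$-translates of the cells cover $\cX$, and the number of cells is
at most $D^n \binom{qn+n}{n} \leq (eD(q+1))^n$.  Put
$\nu_{\Sigma} = \sum_l 1_{J_l}$.  Then $\int \nu_{\Sigma} = n/q$, and
the values at $\tau$ of two members of $\Sigma$ are at distance at most
$\nu_{\Sigma}(\tau)$.

Suppose that the cells $\Sigma$ and $\Sigma'$ contain a far pair
$f,f'$.  By \eqref{equ:omega}, the expectation of
$\int \omega (\nu_{\Sigma} + \nu_{\Sigma'})$ is
$4\lambda(k+1)/q \leq 1/16$.  So this integral exceeds $1/4$ with
probability at most $1/4$.  By lemma \ref{lem:pair}, with probability at
least $1/4$ the integral is at most $1/4$ and
$|\psi(f) - \psi(f')| > 1/2$.  In that event, each value of $\psi$ on
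$\Sigma$ differs from each value on $\Sigma'$ by more than $1/4$.

Take $Ln$ independent copies of $\psi$.  The probability that they all
fail for some such pair of cells is at most
\[
  (eD(q+1))^{2n} (3/4)^{Ln},
\]
which is less than $1$ because $\log(4/3) > 1/4$.
\end{proof}

\begin{Construction}
\label{con:displacement}
For $f \in \cX$ and each $\tau$, the map $g \mapsto gf(\tau)$ is a
bijection of $G$.  Hence
\[
  \sum_{g \in G} \big( 1 - \delta(f,gf) \big) \leq D^r,
\]
so at most $m$ elements $g$ have $\delta(f,gf) < 1/2$.  List the
corresponding numbers $\delta(f,gf)$ in increasing order with
multiplicity, and fill up the list with copies of $1/2$ to obtain
\[
  \delta_1(f) \leq \cdots \leq \delta_m(f).
\]
The functions $\delta_l$ are $G$-invariant.  Replacing $f$ by $f'$
changes each $\delta(f,gf)$ by at most $2\delta(f,f')$, so the same
holds for each $\delta_l$.  Thus $\delta_l$ has the constant weight
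$2/(nr)$.
\end{Construction}

\begin{Proposition}
\label{pro:cover}
The space $\cX$ is covered by $G$-invariant open sets $U_1,\ldots,U_n$
such that each connected component of each $U_c$ has a virtually abelian
stabilizer.
\end{Proposition}

\begin{proof}
Consider the $N = Ln + m \leq (L+1)n$ functions $4\psi_i$ and
$20m\delta_l$.  By lemma \ref{lem:family} and \eqref{equ:choice_n}, the
sum of the integrals of their squared weights, divided by $n$, is at
most
\[
  \frac{256L\lambda^2}{a} + m \Big( \frac{40m}{nr} \Big)^2
  \leq \frac{17^2 L\lambda^2}{a}.
\]
So \eqref{equ:choice_a} implies \eqref{equ:small}, and lemma
\ref{lem:grid} gives a cover.  Let $\Phi$ be a component of one of its
members, and let $\Gamma$ be the stabilizer of $\Phi$.

Each $\delta_l(\Phi)$ lies in an interval of length $1/(20m)$.  These
$m$ intervals cannot cover $(2/5,1/2)$, so some $\theta \in (2/5,1/2)$
is in none of them.  Then $\delta(f,gf) \neq \theta$ for all
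$f \in \Phi$ and $g \in G$.  Since $\Phi$ is connected, the finite set
\[
  \Theta = \{\, g \in G \mid \delta(f,gf) < \theta \,\}
\]
does not depend on $f \in \Phi$.  Replacing $f$ by $\gamma f$ shows
$\gamma\Theta\gamma^{-1} = \Theta$ for $\gamma \in \Gamma$.

Fix $f_0 \in \Phi$.  By lemma \ref{lem:family}, no two points of $\Phi$
are far.  So $\Phi$ is covered by the relatively open sets
\[
  O_g = \{\, f \in \Phi \mid \delta(f,gf_0) < \theta/2 \,\}.
\]
If $O_g$ meets $O_{g'}$, then $g^{-1}g' \in \Theta$.  By connectedness,
all $g$ with $O_g \neq \emptyset$ lie in one left coset of
$\langle \Theta \rangle$.  Since $\gamma f_0 \in O_{\gamma}$ for
$\gamma \in \Gamma$, this gives $\Gamma \subseteq \langle \Theta \rangle$.

The kernel of the conjugation action of $\Gamma$ on the finite set
$\Theta$ has finite index in $\Gamma$.  It lies in the centre of
$\langle \Theta \rangle$, so it is abelian.
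\end{proof}

\begin{Definition}
For $0 \leq j \leq n$, let $P_j$ be the free abelian group on the
admissible tuples $(g_0,\ldots,g_j)$.  With the diagonal action and the
differential
\[
  \partial(g_0,\ldots,g_j)
  = \sum_i (-1)^i (g_0,\ldots,\widehat{g_i},\ldots,g_j),
\]
this gives a complex $P$ of $\BZ G$-modules, augmented by
$(g_0) \mapsto 1$.
\end{Definition}

\begin{Theorem}
\label{thm:compression}
There is an augmented complex $C$ of permutation $\BZ G$-modules with
finitely generated virtually abelian stabilizers, concentrated in
homological degrees $0,\ldots,n-1$, and a $G$-equivariant chain map
$\kappa : P \rightarrow C$ which preserves the augmentations.
\end{Theorem}

\begin{proof}
Take the cover from proposition \ref{pro:cover}.  By the last sentence
of definition \ref{def:steps}, there is $\eta > 0$ such that each open
ball of radius $\eta$ in $\cX$ lies in some $U_c$.  Let the
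{\em colour} of $f$ be the least such $c$ for the ball around $f$.
Colours are $G$-invariant.

Definition \ref{def:steps} gives an equivariant chain map from $P$ to
the singular complex of $\cX$.  There are finitely many orbits of
admissible tuples.  So after a fixed number of barycentric subdivisions,
all the resulting singular simplices have diameter less than $\eta$.
Call these simplices and their faces {\em small}.  They form finitely
many orbits.

Form a graph on the vertices of the small simplices by joining two
vertices if they have the same colour and belong to a common small
simplex.  Each component of this graph has a colour $c$ and lies in a
component of $U_c$, so its stabilizer is virtually abelian.  The
stabilizer acts freely on the vertices of this connected graph, with
finitely many orbits of vertices and edges, so it is finitely generated.

Let $\cN$ be the simplicial complex whose vertices are the components of
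the graph, and where each small simplex gives the simplex consisting of
the components of its vertices.  Distinct vertices of a simplex of $\cN$
have distinct colours, so $\dim \cN \leq n-1$.  Orient the simplices by
the order of the colours.  The simplicial chain complex $C$ then
consists of permutation modules.  Its stabilizers are subgroups of
vertex stabilizers, so are finitely generated and virtually abelian.

Send a small simplex to the oriented simplex formed by the components of
its vertices, or to zero if there is a repetition.  This is an
equivariant chain map, and composing it with the subdivision gives
$\kappa$.
\end{proof}

\section{Controlled complexes}
\label{sec:controlled}

Here the geometry is converted into the vanishing statement
\eqref{equ:vanishing}.  The group $G$ is again arbitrary.

\begin{Definition}
\label{def:controlled}
A complex $X$ of $RG$-modules is {\em controlled} if there are a finite
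set $S \subseteq G$ and $R$-linear maps $\pi : X^i \rightarrow X^i$ such
that the maps $\pi_g = g\pi g^{-1}$ satisfy the following.
\begin{enumerate}
  \item For each $x$, almost all $\pi_g x$ vanish and
        $\sum_g \pi_g x = x$.
  \item $\pi_{g'} \partial_X \pi_g = 0$ unless $g^{-1}g' \in S$.
\end{enumerate}
The same set $S$ must work in all degrees.
\end{Definition}

\begin{Remark}
\label{rmk:free}
For a free module with a basis, let $\pi$ keep the coefficient of
$1 \in G$ in each coordinate.  This shows that a complex of free modules
is controlled if all entries of its differentials are supported on one
finite set.  The ranks may be infinite.
\end{Remark}

\begin{Theorem}
\label{thm:controlled}
If $X$ in $\sK$ is controlled, then $e^*X = 0$.
\end{Theorem}

\begin{proof}
Enlarge $S$ so that it is symmetric and contains $1$.  Apply theorem
\ref{thm:compression} to the subgroup $\langle S \rangle$ and induce to
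$G$, keeping the notation $\kappa : P \rightarrow C$.  Then $P_j$ has
the $G$-translates of the admissible tuples as a basis.

For $0 \leq j \leq n$, define $\rho_j : X^i \rightarrow P_j \otimes X^{i+j}$
by
\[
  \rho_j(x) = \sum_{g_0,\ldots,g_j} (g_0,\ldots,g_j) \otimes
  \pi_{g_j} \partial_X \pi_{g_{j-1}} \cdots \partial_X \pi_{g_0} x.
\]
The sum is finite by condition (1) of definition \ref{def:controlled}.
By condition (2), only tuples with $g_{l-1}^{-1}g_l \in S$ contribute,
and these are in $P_j$.  The map $\rho_j$ is $RG$-linear.

Apply $\partial \otimes 1$ to $\rho_{j+1}(x)$ and use
$\sum_g \pi_g = 1$.  Deleting the first entry gives
$\rho_j(\partial_X x)$.  Deleting an inner entry gives zero, because
$\partial_X^2 = 0$.  Deleting the last entry gives
$(-1)^{j+1}(1 \otimes \partial_X)\rho_j(x)$.  Hence
\begin{equation}
\label{equ:rho}
  \rho_j \partial_X = (\partial \otimes 1)\rho_{j+1}
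  + (-1)^j (1 \otimes \partial_X)\rho_j
  \qquad (0 \leq j < n).
\end{equation}

Put
\[
  \sigma = \sum_{j=0}^{n-1} (\kappa_j \otimes 1)\rho_j :
  X \longrightarrow C \otimes X.
\]
Applying $\kappa_j \otimes 1$ to \eqref{equ:rho} shows that $\sigma$ is
a chain map.  For $j = n-1$, this uses
$\kappa_{n-1}\partial = \partial\kappa_n = 0$, which holds because
$C_n = 0$.  The composition of $\sigma$ with the augmentation
$C \otimes X \rightarrow X$ is $\sum_g \pi_g = 1$.

So $X$ is a direct summand of $C \otimes X$, and $e^*(C \otimes X) = 0$
by lemma \ref{lem:abelian}.
\end{proof}

\begin{Remark}
In particular, a controlled complex in $\sE(G)$ is contractible.  Remark
\ref{rmk:Thompson} shows that control cannot be replaced by finite
generation of the individual terms.
\end{Remark}

\section{Moore's conjecture}
\label{sec:Moore}

This section returns to modules.  It gives a general criterion for
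projectivity, deduces the finitely generated case of Moore's conjecture,
and ends with two further consequences.

\begin{Lemma}
\label{lem:splitting}
Let $0 \rightarrow M \rightarrow X^0 \rightarrow X^1 \rightarrow \cdots$
be exact, where $X$ is a controlled complex of projective $RG$-modules.
Suppose that the cycle modules of $X$, including $M$, are projective
over $RF$ for each finite subgroup $F$.  Then $M$ is projective over
$RG$.
\end{Lemma}

\begin{proof}
Splice $X$ with a projective resolution of $M$ to get an exact complex
$Y$.  All cycle modules of $Y$ are projective over each finite subgroup,
so $Y$ is in $\sE(G)$.  By theorem \ref{thm:controlled} and proposition
\ref{pro:adjoint}, the inclusion $X \rightarrow Y$ has a null homotopy
$h$.  For $x \in M$, this gives $x = \partial_Y h^0 x$.  So the
restriction of $h^0$ to $M$ splits the surjection $Y^{-1} \rightarrow M$.
\end{proof}

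\begin{Theorem}
\label{thm:criterion}
Let $G$ act by automorphisms on a commutative ring $A \supseteq \BZ$ for
which $\overline{A} = A/\BZ$ is a free abelian group.  Let $M$ be a
finitely generated $RG$-module such that $A \otimes M$ is projective.
Then $M$ is projective if and only if it is projective over $RF$ for
each finite subgroup $F$ of $G$.
\end{Theorem}

\begin{proof}
Necessity is clear.  For the converse, splice the exact sequences
\[
  0 \rightarrow \overline{A}^{\otimes i} \otimes M
  \longrightarrow A \otimes \overline{A}^{\otimes i} \otimes M
  \longrightarrow \overline{A}^{\otimes (i+1)} \otimes M \rightarrow 0
\]
to get an exact sequence
$0 \rightarrow M \rightarrow X^0 \rightarrow X^1 \rightarrow \cdots$
with $X^i = A \otimes \overline{A}^{\otimes i} \otimes M$.  Since
$\overline{A}$ is free over $\BZ$, the $X^i$ are projective, and the
cycle modules are projective over finite subgroups.  By lemma
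\ref{lem:splitting}, it remains to show that $X$ is controlled.

Let $x_1,\ldots,x_u$ generate $M$, let
$\varphi : (RG)^u \rightarrow M$ be the corresponding surjection, and
put $M_0 = \sum_l Rx_l$.  The map
$1 \otimes \varphi : A \otimes (RG)^u \rightarrow A \otimes M$ has an
$RG$-linear section $s_0$.  The formula
$s(\alpha \otimes x) = \alpha \cdot s_0(1 \otimes x)$ gives a section
which is both $RG$-linear and $A$-linear.  Let $S$ be the finite set of
group elements which occur in the elements $s(1 \otimes x_l)$.

Let $\operatorname{pr}$ be the endomorphism of $(RG)^u$ which keeps the
coefficients of $1 \in G$, and put
\[
  \pi = (1 \otimes \varphi)(1 \otimes \operatorname{pr})s :
  A \otimes M \longrightarrow A \otimes M.
\]
This satisfies condition (1) of definition \ref{def:controlled}.  The
image of $\pi_g$ lies in $A \otimes gM_0$.  Moreover, $s$ maps
$A \otimes gM_0$ to elements supported on $gS$, so $\pi_{g'}$
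annihilates $A \otimes gM_0$ unless $g^{-1}g' \in S$.

Extend $\pi$ to $X^i$ by the identity on $\overline{A}^{\otimes i}$.
The differential of $X$ is the identity on the tensor factor $M$, so the
image of $\partial_X\pi_g$ lies in
$A \otimes \overline{A}^{\otimes (i+1)} \otimes gM_0$.  This proves
condition (2).
\end{proof}

\begin{Remark}
The next proof uses Chouinard's theorem: for a finite group $F$ and any
ring $R$, an $RF$-module is projective if it is projective over $RE$ for
each elementary abelian subgroup $E$ of $F$.  See \cite{Chouinard} or
\cite[thm.\ 2.4]{Aljadeff}.
\end{Remark}

\begin{Theorem}
\label{thm:Moore}
Let $R$ be a ring, $G$ a group, and $H$ a subgroup of finite index such
that $(G,H,R)$ satisfies Moore's condition.  Then each finitely
generated $RG$-module $M$ which is projective over $RH$ is projective
over $RG$.
\end{Theorem}

\begin{proof}
Let $E$ be a finite elementary abelian $p$-subgroup of $G$.  If $p$ is
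invertible in $R$, then $M$ is projective over $RE$ by averaging, since
it is projective over $R$.  Otherwise Moore's condition forces
$E \subseteq H$, and again $M$ is projective over $RE$.  By Chouinard's
theorem, $M$ is projective over each finite subgroup.

Let $A$ be the ring of functions $G/H \rightarrow \BZ$.  Then $A/\BZ$ is
free abelian, and $A \otimes M \cong \Ind_H^G M$ is projective.  Now
apply theorem \ref{thm:criterion}.
\end{proof}

\begin{Remark}
Let $B$ be the ring of bounded functions $G \rightarrow \BZ$.  An
$RG$-module $M$ is {\em cofibrant} in the sense of Benson if
$B \otimes M$ is projective.  In \cite{Benson}, projectivity of such
modules is detected on finite subgroups when $G$ is in
${\bf LH}\mathfrak{F}$.  For finitely generated modules, the hypothesis
on $G$ can be dropped.
\end{Remark}

\begin{Theorem}
A finitely generated cofibrant $RG$-module is projective if it is
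projective over each finite subgroup of $G$.
\end{Theorem}

\begin{proof}
The abelian group $B$ is free by N\"obeling's theorem, see
\cite[sec.\ 1]{ERcofibrant}.  Hence so is $B/\BZ$, which is isomorphic
to the subgroup of functions vanishing at $1$.  Apply theorem
\ref{thm:criterion} with $A = B$.
\end{proof}

\begin{Theorem}
Let
$0 \rightarrow M \rightarrow Q^0 \rightarrow \cdots \rightarrow Q^v
\rightarrow M \rightarrow 0$
be an exact sequence of $RG$-modules, with each $Q^i$ finitely generated
and projective.  If $M$ is projective over each finite subgroup of $G$,
then $M$ is projective.
\end{Theorem}

\begin{proof}
Repeating the sequence gives a periodic coresolution $X$ of $M$.  Its
cycle modules are syzygies of $M$, so they are projective over finite
subgroups.  On each $Q^i$, define $\pi$ as in the proof of theorem
\ref{thm:criterion} with $A = \BZ$.  Only finitely many differentials
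occur in $X$.  Let $S$ consist of the group elements which occur when a
differential, followed by the chosen section, is applied to a chosen
generator.  This set is finite and shows that $X$ is controlled, so
lemma \ref{lem:splitting} applies.
\end{proof}

\end{document}
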